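\documentclass[11pt]{amsart}

\usepackage{palatino}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{maintheorem}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tb}{\mathit{tb}}

\title{Trivial tunnels and the Giroux Correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that two open books supporting the same contact structure on a closed $3$--manifold admit a common positive stabilisation. The contact structure may be tight or overtwisted. A Legendrian graph whose exterior is a tight handlebody determines an open book up to positive stabilisation, and we show that this class is unchanged by adding any Legendrian edge which is trivial in the smooth sense. An elementary piecewise linear argument then enlarges any two Heegaard spines to a single graph by adding trivial edges. The proof uses neither bypasses nor bifurcations of characteristic foliations.
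\end{abstract}

\maketitle

\section{Introduction}

This paper gives a short proof of the hard direction of the Giroux Correspondence in dimension three. From contact topology we need only the basic properties of convex surfaces, contact handles and tight balls. The one step which compares the two open books with each other is purely topological.

Open books go back to Alexander \cite{Al}, and Stallings showed that plumbing a Hopf band to a page produces a new one \cite{St}. Thurston and Winkelnkemper built a contact structure from every open book \cite{TW}, and Torisu described this structure in terms of the induced Heegaard splitting \cite{To}. Giroux showed that every contact structure arises in this way, and he stated the following theorem with an outline of a proof \cite{Gi02}.

\begin{maintheorem}[Giroux Correspondence]\label{thm:main}
Suppose that two open book decompositions of a closed oriented $3$--manifold support isotopic contact structures. Then they become isotopic after finitely many positive stabilisations of each.
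\end{maintheorem}

Licata and V\'ertesi proved Theorem~\ref{thm:main} for tight contact structures \cite{LV}. They discretise isotopies of Heegaard surfaces and of compressing discs into bypasses, and they analyse four moves on disc systems in local models. Breen, Honda and Huang proved a version in all odd dimensions by studying families of hypersurfaces \cite{BHH}. They also point to a three-dimensional account in a 2018 thesis of Williams, which we have not seen. Licata, Scharitzer and V\'ertesi extended \cite{LV} to overtwisted manifolds by adding a classification of the moves between bypass decompositions of a thickened surface \cite{LSV}. The proof below covers all contact structures and needs none of these tools.

We work with the following special case of the tight Heegaard splittings of \cite{LV}.

\begin{definition}\label{def:semi}
A Heegaard splitting $\cH=(\Sigma,U,V)$ of $(M,\xi)$ is \emph{semi-convex} if $U$ is a standard neighbourhood of a Legendrian graph and $\xi|_V$ is tight.
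\end{definition}

Drilling $V$ along suitable Legendrian graphs in a system of compressing discs turns such a splitting into an open book, called a \emph{refinement} of $\cH$.

\begin{theorem}\label{thm:class}
Any two refinements of a semi-convex splitting $\cH$ admit a common positive stabilisation. The resulting stabilisation class $[\cH]$ does not change when we drill out of $V$ a Legendrian arc which ends on the dividing set and is smoothly boundary parallel.
\end{theorem}

No condition is placed on the twisting of the arc. This frees us to compare two open books by topology alone. Call a connected graph a \emph{spine} if its exterior is a handlebody. An \emph{expansion} of a graph adds edges one at a time, each of which either has a free end or is parallel to the graph already built (Definition~\ref{def:exp}).

\begin{theorem}\label{thm:spines}
Any two disjoint spines in a closed oriented $3$--manifold have a common expansion.
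\end{theorem}

Theorem~\ref{thm:main} follows quickly. Each open book is carried by a Legendrian spine with tight complement. We take a common expansion of the two spines and make it Legendrian. Exteriors only shrink as edges are added, so they stay tight, and Theorem~\ref{thm:class} applies at every step.

Several of the ideas are borrowed. The plan of passing to a common subdivision and making it Legendrian is Giroux's \cite{Gi02} (see also \cite{Et}), and it is modelled on Siebenmann's proof of the Reidemeister--Singer Theorem \cite{Si}. Theorem~\ref{thm:spines} is a form of that classical theorem. Refinement is due to Licata and V\'ertesi, and the first sentence of Theorem~\ref{thm:class} is a one-sided version of \cite[Theorem~5.10]{LV}. Our Lemma~\ref{lem:cancel} plays the role of their result on bypasses disjoint from product discs \cite[Section~3.2]{LV}. No result of \cite{LV} is assumed. The contribution here is to derive both parts of Theorem~\ref{thm:class} from that single lemma, by comparing only disjoint disc systems, and to observe that nothing more is needed from contact topology.

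\subsection{Reading guide and open questions}
Section~\ref{sec:background} states the standard results that we use, and experts may skim it for notation. Section~\ref{sec:decomp} proves the cancellation lemma, which is our only means of recognising a positive stabilisation. Theorem~\ref{thm:class} is proved in Section~\ref{sec:semi} and Theorem~\ref{thm:spines} in Section~\ref{sec:spines}; the latter section can be read on its own. Section~\ref{sec:GC} combines the two, and Section~\ref{sec:ot} comments on the overtwisted case. We do not revisit the other parts of the Correspondence, namely that supporting open books exist and that positive stabilisation preserves the supported contact structure; see \cite{Gi02,Et}.

Our argument gives no control on the size of the common stabilisation.

\begin{question}
Can the number of stabilisations needed in Theorem~\ref{thm:main} be bounded in terms of the Euler characteristics of the two pages?
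\end{question}

\section{Background}\label{sec:background}

Throughout, $M$ is closed, connected and oriented, and $\xi$ is positive and cooriented. All graphs and discs are tame, and in purely topological statements we move freely between the smooth and PL categories. We write $\nu(\cdot)$ for a thin neighbourhood, and we take closures after removing one. When an ambient isotopy is applied, all objects are carried along and keep their names.

\subsection{Convex surfaces}

References for this subsection are \cite{Gi91,Ka,Ho}. A surface $S$ is \emph{convex} if it is transverse to a contact vector field. The flow of the field gives an invariant collar $S\times I$, and we call the $I$--direction \emph{vertical}. The \emph{dividing set} $\Gamma_S$ is the curve along which the field lies in $\xi$. It separates $S$ into regions $R_+$ and $R_-$. We write $\Gamma$ for the dividing set on the boundary of the $3$--manifold under discussion. A \emph{convex isotopy} is an isotopy through convex surfaces.

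A tight manifold with convex boundary remains tight when an invariant collar of any length is attached, because the inward flow pushes every compact set back inside. In particular, it has a tight neighbourhood.

\begin{theorem}[Legendrian Realisation Principle \cite{Gi91,Ho,HKM}]\label{thm:lerp}
Let $S$ be a convex surface, either closed or with Legendrian boundary in standard position. Let $C\subset S$ be a properly embedded graph with no interior univalent vertices, which is transverse to $\Gamma_S$ and is Legendrian near $\Gamma_S\cup\partial S$. Suppose that every component of $S\setminus(C\cup\Gamma_S)$ abuts $\Gamma_S$. Then some ambient isotopy moves $S$ by a convex isotopy and makes $C$ Legendrian. It may be supported in an arbitrarily thin collar $S\times I$ and be stationary near $(\Gamma_S\cup\partial S)\times I$.
\end{theorem}

The principle is often stated with only $\Gamma_S$ fixed, but the usual proof gives the form above. The new characteristic foliation, and the invariant contact form inducing it, can be chosen to agree with the old ones near $\Gamma_S\cup\partial S$. Moser's vector field then vanishes over that region.

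\begin{theorem}[\cite{Gi91,El,Ka,Ho}]\label{thm:disc}
Let $V$ be tight with convex boundary, and let $D\subset V$ be a properly embedded disc with Legendrian boundary. Then $\partial D$ meets $\Gamma$. After a $C^0$--small isotopy fixing $\partial D$, the disc is convex and is vertical near its boundary, which is then in standard position. Its dividing set $\Gamma_D$ consists of arcs, whose endpoints alternate along $\partial D$ with the points of $\partial D\cap\Gamma$.
\end{theorem}

\begin{theorem}[\cite{Gi91,El,Be}]\label{thm:ball}
A tight ball with convex boundary has a connected dividing set and embeds in the standard contact $S^3$. The standard $S^3$ is tight, and every Legendrian unknot in it has $\tb\le-1$.
\end{theorem}

\subsection{Contact handles}\label{sec:handles}

References for this subsection are \cite{Gi91,HKM,Oz,Et}. A Legendrian graph $K$ has a \emph{standard neighbourhood} $\nu(K)$, made of a contact $0$--handle for each vertex and a contact $1$--handle for each edge. It is unique up to convex isotopy, and $\nu(K)\setminus K$ is a half-infinite invariant collar of its boundary. When $K$ is connected we call $\nu(K)$ a \emph{contact handlebody}. Adding an edge with a free end changes $\nu(K)$ only by a convex isotopy. Any graph can be made Legendrian by an ambient isotopy that fixes a given Legendrian subgraph.

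The \emph{ribbon} $F$ of $K$ is the surface obtained by thickening $K$ along $\xi$. After rounding corners,
\[
(\nu(K),\Gamma)\cong(F\times[-1,1],\ \partial F\times\{0\}).
\]
We call any manifold with a dividing set of this form a \emph{product}. A \emph{product disc} is a properly embedded disc whose boundary meets $\Gamma$ transversely in exactly two points. This is a smooth notion: the disc need not be convex. Each properly embedded arc $a\subset F$ gives a product disc $a\times[-1,1]$.

Let $U$ be a contact handlebody with ribbon $F$ and exterior $V$. We use two operations.

\smallskip
\noindent\emph{Drilling.} A \emph{tunnel graph} is a Legendrian graph $X\subset V$ which meets $\partial V$ only in univalent vertices, called \emph{feet}. We require that every component has a foot, that the feet lie on $\Gamma$, and that $X$ is vertical near them. A \emph{tunnel} is a tunnel graph which is a properly embedded arc. The union $U\cup\nu(X)$ is again a contact handlebody. Its ribbon $F[X]$ is formed by joining the ribbon of $X$ to $F$ along $\Gamma$ at the feet. The meridian disc of any edge of $X$ is a product disc in $U\cup\nu(X)$.

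Tunnel graphs can be carried along any convex isotopy of $\partial V$. Indeed, over a short time interval the surfaces are all transverse to the vertical direction in one invariant collar. We push $X$ past this collar with the inward flow and prolong its ends vertically. A change of contact vector field moves $\Gamma$ by an isotopy, which the ends of $X$ can follow.

\smallskip
\noindent\emph{Cutting.} Consider disjoint product discs in $U$ or in $V$, lying in an open set on which $\xi$ is tight. By Theorems~\ref{thm:lerp} and \ref{thm:disc}, we may make them convex with one dividing arc each, without leaving that open set. A neighbourhood of each disc is then a contact $1$--handle on the side containing it. Cutting along the disc leaves a convex boundary, on which each of the two copies of the disc carries a single dividing arc. Cutting $U$ along $a\times[-1,1]$ cuts $F$ along $a$, and the handle removed from $U$ is the neighbourhood of a tunnel in the enlarged exterior.

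\begin{lemma}\label{lem:product}
A connected tight manifold with convex boundary which is cut into balls by disjoint product discs is a contact handlebody, and hence a product.
\end{lemma}

\begin{proof}
The balls are tight, so they are contact $0$--handles by Theorem~\ref{thm:ball}. Undoing the cuts attaches contact $1$--handles.
\end{proof}

\section{Decompositions of contact manifolds}\label{sec:decomp}

\subsection{Heegaard splittings and open books}

An open book is determined up to isotopy by any one of its pages, so we regard open books as surfaces in $M$ up to smooth isotopy. Two pages together form a Heegaard surface, and each side is a product with respect to the binding. Conversely, if a product $F\times[-1,1]\subset M$ has an exterior which is also a product, then $F$ is a page of an open book.

\begin{theorem}[\cite{To}; see also \cite{Et}]\label{thm:torisu}
If an open book supports $\xi$, then after an isotopy its Heegaard surface is convex, the dividing set is the binding, and $\xi$ is tight on both handlebodies.
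\end{theorem}

\begin{corollary}\label{cor:spine}
If an open book supports $\xi$, then its page is isotopic to the ribbon of a Legendrian spine $K$ such that $\xi$ is tight on $M\setminus K$.
\end{corollary}

\begin{proof}
Let $U$ and $V$ be the handlebodies of Theorem~\ref{thm:torisu}. By Lemma~\ref{lem:product} we may take $U=\nu(K)$. The page and the ribbon of $K$ are both isotopic to $R_+\subset\partial U$. Finally, $M\setminus K$ is $V$ with an invariant collar attached.
\end{proof}

\subsection{Stabilising open book decompositions}

A \emph{positive Hopf band} is an unknotted annulus with framing $-1$, such as the ribbon of the Legendrian unknot with $\tb=-1$. A \emph{positive stabilisation} of a page $F$ along a properly embedded arc $a$ is a surface $F\cup\Lambda$, where $\Lambda$ is a positive Hopf band in a ball and both $\Lambda$ and the ball meet $F$ exactly in a neighbourhood of $a$. The result is again a page \cite{St,Gi02}. We write $F\sim F'$ if $F$ and $F'$ become isotopic after finitely many positive stabilisations of each.

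The next lemma is well known, and the argument appears in \cite[Section~3.2]{LV}.

\begin{lemma}\label{lem:equiv}
The relation $\sim$ is an equivalence relation.
\end{lemma}

\begin{proof}
Stabilisation along $a$ is a connected sum with the positive Hopf open book of $S^3$, and it alters the open book only in a small neighbourhood of $a$. Sliding $a$ through the pages changes the result by an isotopy. Given two single stabilisations of one open book, we may therefore place their arcs on different pages, with different endpoints, and perform both. The outcome is a single stabilisation of each. Filling in a grid of such squares shows that any two iterated stabilisations of one open book have a common stabilisation. This gives transitivity.
\end{proof}

The following lemma says that cancelling pairs of product discs in a tight region are positive stabilisations.

\begin{lemma}[Cancellation]\label{lem:cancel}
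Let $U\subset M$ be a product over $F$ with convex boundary, and let $V$ be its exterior. Let $A_1,\dots,A_n\subset U$ be the product discs over disjoint arcs in $F$, and let $F_0$ be the result of cutting $F$ along these arcs. Let $\Delta_1,\dots,\Delta_n$ and the members of a family $\cP$ be mutually disjoint product discs in $V$. Suppose that
\begin{enumerate}
\item $\partial A_i$ meets $\partial\Delta_i$ transversely in one point, and it misses $\cP$ and every $\Delta_j$ with $j<i$;
\item $\cP$ cuts $W=V\cup\nu(A_1)\cup\dots\cup\nu(A_n)$ into balls;
\item $V\cup A_1\cup\dots\cup A_n$ has a tight neighbourhood.
\end{enumerate}
Then $F_0$ is a page, and $F$ is obtained from it by $n$ positive stabilisations.
\end{lemma}

\begin{proof}
All cuts are made inside the tight neighbourhood given by (3). Thus $W$ is tight, and Lemma~\ref{lem:product} shows that $F_0$ is a page.

Suppose first that $n=1$. The handle $\nu(A_1)$ is the neighbourhood of a tunnel $l\subset W$, and $F=F_0\cup b$ for a band $b$ along $l$. Cut $W$ along $\cP$, and let $B$ be the tight ball which contains $l$. The disc $\Delta_1$ lies in $B\setminus\nu(l)$ and runs once over $l$. Hence $l$ is unknotted in $B$, and $\Delta_1$ cuts $B\setminus\nu(l)$ into a ball. We record that $\cP\cup\Delta_1$ cuts $V$ into balls.

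The region $R_+(\partial B)$ is a disc, and each copy of a disc of $\cP$ meets it in a half-disc at its boundary. So the feet of $l$ are joined by an arc $a\subset R_+(\partial B)$ which avoids these copies. We may identify $F_0$ with $R_+(\partial W)$, and then $a\subset F_0$. Since $l$ is unknotted, it is parallel to $a$ in $B$. It follows that $F$ is obtained from $F_0$ by plumbing on the unknotted annulus $\Lambda=\nu(a)\cup b$.

To find the framing of $\Lambda$, embed $B$ in the standard $S^3$. The complementary ball $B'$ is a contact $0$--handle, so $B'\cup\nu(l)$ is a standard neighbourhood of a Legendrian unknot $u$. Its ribbon is isotopic to $R_+(\partial B)\cup b$, and hence to $\Lambda$. Its dividing set consists of two longitudes with framing $\tb(u)$, so it meets the boundary of any Seifert disc in at least $2|\tb(u)|$ points. But $\Delta_1$ is both a Seifert disc and a product disc, which gives $|\tb(u)|\le1$. By Theorem~\ref{thm:ball}, $\tb(u)=-1$. Thus $\Lambda$ is a positive Hopf band.

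For general $n$, put $V_i=V\cup\nu(A_{i+1})\cup\dots\cup\nu(A_n)$. By (1), the discs $\Delta_1,\dots,\Delta_i$ and those of $\cP$ are product discs in $V_i$. For $i=1,\dots,n$ in turn, apply the first case to $V_i$, with the pair $(A_i,\Delta_i)$ and the family $\cP\cup\Delta_1\cup\dots\cup\Delta_{i-1}$. The fact recorded at each step is hypothesis (2) for the next.
\end{proof}

\section{Semi-convex Heegaard splittings}\label{sec:semi}

In this section $\cH=(\Sigma,U,V)$ is a semi-convex splitting, considered up to convex isotopy, and $F$ is the ribbon of $U$. A \emph{disc system} for $V$ is a family of disjoint properly embedded discs which cuts $V$ into a single ball.

\subsection{Refinement}

The following construction is adapted from \cite[Section~5]{LV}. We keep only its smooth outcome, and do not ask that the discs remain convex or have Legendrian boundary.

\begin{definition}
A \emph{refined disc} in $V$ is a properly embedded disc $D$ together with a tunnel graph $X\subset D$, possibly empty, such that the components of $D\setminus\nu(X)$ are product discs in $V\setminus\nu(X)$. We call these components the \emph{pieces} of $D$. If $\cD$ is a disc system made of refined discs and $X$ is the union of their tunnel graphs, then $F[X]$ is a \emph{refinement} of $\cH$.
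\end{definition}

Here $\nu(X)$ is as thin as we like, and the meridian of each edge of $X$ crosses $D$ once on either side of that edge. The pieces of $\cD$ cut the tight manifold $V\setminus\nu(X)$ into a ball, so a refinement is a page by Lemma~\ref{lem:product}. When a tunnel graph is carried along a convex isotopy, a disc containing it follows by isotopy extension and remains refined. Convexly isotopic splittings therefore have the same refinements.

\begin{lemma}\label{lem:exist}
Let $\cD$ be a family of disjoint properly embedded discs in $V$ such that $\Sigma\setminus\partial\cD$ is connected. Let $N$ be a neighbourhood of $\cD$, and let $Z$ be a finite union of tunnel graphs. Then there is an ambient isotopy after which $\cD$ is isotopic within $N$ to a family of refined discs. The ambient isotopy moves $\Sigma$ by a convex isotopy, is supported in an arbitrarily thin collar of $\Sigma$, and is stationary near $Z\cup\Gamma$.
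\end{lemma}

\begin{proof}
Perturb $\partial\cD$ near $\Gamma$ so that it follows the characteristic foliation there. Since $\Sigma\setminus\partial\cD$ is connected, Theorem~\ref{thm:lerp} makes $\partial\cD$ Legendrian. We use a collar so thin that $Z$ meets it only in $\Gamma\times I$, and this gives the required ambient isotopy. From now on $\partial\cD$ is fixed.

Make each disc $D$ convex by Theorem~\ref{thm:disc}. A component of $D\setminus\Gamma_D$ meets $\partial D$ in some number $m$ of arcs, each containing one point of $\Gamma$. If $m\ge2$, draw in this component a star with $m$ legs which end vertically at these $m$ points. Let $X$ be the union of the stars. Each component of $D\setminus X$ contains exactly one arc of $\Gamma_D$. Theorem~\ref{thm:lerp}, applied in a thin collar of $D$, makes $X$ Legendrian and hence a tunnel graph.

It remains to check that the pieces are product discs. As $X$ misses $\Gamma_D$, the contact framing along $X$ agrees with the framing given by $D$. The ribbon of $X$ may therefore be laid flat in $D$, except at the feet, where it makes a quarter turn to meet $\Gamma$. An arc $c$ of $D\cap\partial\nu(X)$ runs from one foot to another, and a single arc of the new dividing set runs alongside it. The two quarter turns take the ends of this dividing arc either to opposite sides of $D$ or to the same side. So we may arrange that it crosses $c$ at most once.

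Now take the piece containing a given arc $\gamma\subset\Gamma_D$. The endpoints of $\gamma$ divide the boundary of the piece into two paths. Each path is either a segment of $\partial D$ containing one point of $\Gamma$, or an arc $c$ as above extended by two segments of $\partial D$ which miss $\Gamma$. Thus each path crosses the new dividing set at most once. On the other hand, an even number of endpoints of $\Gamma_D$ lie between the endpoints of $\gamma$ on $\partial D$, and hence an odd number of points of $\Gamma$. One endpoint of $\gamma$ therefore lies in $R_+$ and the other in $R_-$, so each path crosses exactly once.
\end{proof}

In particular, refinements exist. The next lemma converts a refined disc into a sequence of stabilisations.

\begin{lemma}\label{lem:tree}
Let $(D,X)$ be a refined disc in $V$, and let $\cP$ be a family of disjoint product discs in $V$ which miss $D$.
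\begin{enumerate}
\item[(a)] If $\cP$ cuts $V$ into balls, then $F[X]$ is obtained from $F$ by positive stabilisations.
\item[(b)] Let $A\subset U$ be the product disc over an arc $a\subset F$. Suppose that $\partial A$ misses $\cP$ and meets $\partial D$ transversely in one point, which is not on $\Gamma$. Suppose also that $V\cup A$ has a tight neighbourhood and that $\cP$ cuts $V\cup\nu(A)$ into balls. Then $F[X]$ is obtained from $F\setminus\nu(a)$ by positive stabilisations.
\end{enumerate}
\end{lemma}

\begin{proof}
Form the dual graph of $X$ in $D$, with a vertex for each piece and an edge for each edge of $X$. Choose a spanning tree and a root. In case (b), take the root to be the piece which meets $\partial A$. Number the pieces $\Delta_1,\dots,\Delta_{n+1}$ so that each comes before its parent; the root is then $\Delta_{n+1}$. For $i\le n$, let $A_i$ be a meridian disc of the edge of $X$ dual to the tree edge from $\Delta_i$ to its parent. Then $\partial A_i$ meets $\Delta_i$ once, meets its parent once, and misses all other pieces.

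By planar duality in the sphere $D/\partial D$, severing these $n$ edges leaves a union of trees with exactly one foot each. Drilling out such trees changes $V$ and $F$ only by an isotopy supported near $D$. So cutting $F[X]$ along the arcs which correspond to $A_1,\dots,A_n$ returns $F$, and
\[
(V\setminus\nu(X))\cup\nu(A_1)\cup\dots\cup\nu(A_n)
\]
is isotopic to $V$ relative to $\cP$.

We now apply Lemma~\ref{lem:cancel} to $U\cup\nu(X)$. In case (a) we use the pairs $(A_i,\Delta_i)$ with $i\le n$, all of which lie in the tight manifold $V$. In case (b) we add the final pair $(A,\Delta_{n+1})$.
\end{proof}

\subsection{Invariance of the refinement}

Because Lemma~\ref{lem:tree} applies to any disc disjoint from a given system, we need only the following classical fact.

\begin{lemma}\label{lem:chain}
Any two disc systems $\cD$ and $\cD'$ for a handlebody are joined by a finite sequence of disc systems in which consecutive terms are disjoint.
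\end{lemma}

\begin{proof}
Passing to a parallel copy of $\cD$, we may assume that it is transverse to $\cD'$. If they meet, then an innermost circle or outermost arc of intersection cuts off a subdisc $E\subset\cD'$ whose interior misses $\cD$. Let $D$ be the disc of $\cD$ which meets $\partial E$. Surger $D$ along $E$, and push the result off $D$ towards $E$. We obtain either a sphere and a disc, or two discs. The boundaries of the new discs add up to $\partial D$ in the mod $2$ homology of the boundary surface. Hence one of the new discs forms a disc system together with parallel copies of the other members of $\cD$. This system is disjoint from $\cD$ and meets $\cD'$ in fewer components, so we conclude by induction.
\end{proof}

\begin{proposition}\label{prop:indep}
If $F[X]$ and $F[X']$ are refinements of $\cH$, then $F[X]\sim F[X']$.
\end{proposition}

\begin{proof}
Let $\cD$ and $\cD'$ be the corresponding refined disc systems, which we may assume lie in the same handlebody $V$.

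Suppose first that they are disjoint. Drill out $X$, and let $\cP$ be the family of pieces of $\cD$. Apply Lemma~\ref{lem:tree}(a) to the discs of $\cD'$ one at a time, adding the pieces of each to $\cP$ once its tunnel graph has been drilled. The enlarged family still cuts the remaining handlebody into balls, since a disc cuts a ball into two balls. Thus $F[X\cup X']$ is obtained from $F[X]$ by positive stabilisations. By symmetry, it is also obtained from $F[X']$ in this way.

In general, take a sequence $\cD=\cD_0,\cD_1,\dots,\cD_k=\cD'$ as in Lemma~\ref{lem:chain}. Refine $\cD_1,\dots,\cD_{k-1}$ in turn by Lemma~\ref{lem:exist}. When treating $\cD_j$, let $N$ be disjoint from $\cD_{j-1}\cup\cD_{j+1}$, and let $Z$ be the union of $X$, $X'$ and all the tunnel graphs found so far. The ambient isotopy is stationary near $Z\cup\Gamma$, so the systems already refined remain refined, with isotopic refinements. Consecutive systems remain disjoint. The first case and Lemma~\ref{lem:equiv} finish the proof.
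\end{proof}

We write $[\cH]$ for the $\sim$--class of the refinements of $\cH$. If $F$ is already a page, then $V$ has a disc system made of product discs. These are refined discs with empty tunnel graphs, so $[\cH]$ is the class of $F$.

\begin{proposition}\label{prop:drill}
Let $l\subset V$ be a tunnel which is smoothly boundary parallel. Then the splitting $\cH'$ with handlebodies $U\cup\nu(l)$ and $V'=V\setminus\nu(l)$ is semi-convex, and $[\cH']=[\cH]$.
\end{proposition}

\begin{proof}
The manifold $V'$ is a handlebody because $l$ is boundary parallel, and it is tight because it lies in $V$.

Choose a half-disc between $l$ and $\partial V$. A neighbourhood of it is a ball meeting $\partial V$ in a disc, so $V$ has a disc system $\cD$ which misses it. Refine $\cD$ by Lemma~\ref{lem:exist}, with $Z=l$ and with $N$ disjoint from the half-disc. Let $X$ be the resulting tunnel graph, so that $F[X]$ is a refinement of $\cH$.

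The half-disc meets $V'$ in a disc $D$, and $\cD\cup D$ is a disc system for $V'$. We may assume that $\partial D$ is transverse to $\Gamma$ and crosses the boundary of a meridian disc $A$ of $\nu(l)$ once, away from $\Gamma$. Refine $D$ in $V'$ by Lemma~\ref{lem:exist}, with $Z=X$ and with $N$ disjoint from $\cD$. The proof of that lemma perturbs $\partial D$ only near $\Gamma$, so the single crossing with $\partial A$ survives. Let $Y\subset D$ be the tunnel graph. Then $F[l\cup X][Y]$ is a refinement of $\cH'$.

Apply Lemma~\ref{lem:tree}(b) in the handlebody $V'\setminus\nu(X)$ to the refined disc $(D,Y)$ and the disc $A$, taking $\cP$ to be the pieces of $\cD$. The tightness hypothesis holds because everything has taken place in a small neighbourhood of $V$. Adding $\nu(A)$ to $V'\setminus\nu(X)$ returns $V\setminus\nu(X)$ up to isotopy, and $\cP$ cuts this into a ball. We conclude that $F[l\cup X][Y]$ is obtained by positive stabilisations from $F[l\cup X]$ with the band along $l$ severed. The latter surface is isotopic to $F[X]$.
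\end{proof}

Propositions~\ref{prop:indep} and \ref{prop:drill} together prove Theorem~\ref{thm:class}.

\section{Expanding spines}\label{sec:spines}

There is no contact structure in this section.

\begin{definition}\label{def:exp}
Let $H\subset M$ be a connected graph. An arc $e$ is \emph{trivial over} $H$ if either
\begin{enumerate}
\item[(i)] $e\cap H$ is one endpoint of $e$; or
\item[(ii)] $e\cap H=\partial e$, and some embedded disc $\Delta$ satisfies $\Delta\cap(H\cup e)=\partial\Delta\supset e$.
\end{enumerate}
We call $G$ an \emph{expansion} of $H$, and write $H\nearrow G$, if $G$ is built from $H$ by adding finitely many arcs, each trivial over the graph preceding it.
\end{definition}

In case (ii), the arc $e$ is boundary parallel in the exterior of $H$. Subdividing a trivial arc gives a sequence of trivial arcs. If $H$ lies in the $1$--skeleton $T^{(1)}$ of a triangulation $T$, then the missing side of a triangle with two sides in $H$ is trivial over $H$.

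The next proof is a weak form of the familiar sweep used to collapse a subdivided convex cell; compare \cite{Ch}.

\begin{lemma}\label{lem:sweep}
Let $T$ be a triangulation of $M$, and let $C$ be a subcomplex identified with a linear subdivision of a simplex of dimension $2$ or $3$. If $H\subset T^{(1)}$ is connected and $H\cap C=(\partial C)^{(1)}$, then $H\nearrow H\cup C^{(1)}$.
\end{lemma}

\begin{proof}
Choose a linear height function on the simplex which takes distinct values at the vertices of $C$. We visit these vertices from bottom to top, and at each vertex $v$ we add the missing edges which descend from $v$. There is nothing to do at the lowest vertex.

At any other vertex $v$, we first secure one descending edge. If $v\in\partial C$, then some edge of $\partial C$ descends from $v$, and it is already present. If $v$ is interior, then it is not yet in the graph, and any descending edge may be added by (i).

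The descending directions at $v$ form a convex cone, so the part of the link of $v$ in $C$ lying below $v$ is connected. This part deformation retracts onto the subcomplex $L$ of the link spanned by the lower neighbours of $v$. Hence $L$ is connected. All edges of $L$ are already present. If $ww'$ is an edge of $L$ and $vw$ is present, then the triangle $vww'$ lets us add $vw'$. Working through $L$ in this way adds all the descending edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spines}]
Let $K_0$ and $K_1$ be the spines. Fix a PL structure on $M$ in which both are subpolyhedra, and let $K$ denote either of them. Take a triangulation $S$ in which $K$ is a full subcomplex, and let $S'$ be its barycentric subdivision. The union $U$ of the closed simplices of $S'$ which meet $K$ is a regular neighbourhood of $K$ \cite{RS}.

We claim that $K\nearrow U^{(1)}$. A vertex $w$ of $U\setminus K$ is the barycentre of a simplex $\sigma$ of $S$, and its neighbours in $K$ are the vertices of the subdivided face $\sigma\cap K$. This face is connected. So we may join $w$ to one of these neighbours by (i), and to the others across triangles. Do this for every $w$. Each remaining edge of $U$ spans a triangle with some vertex of $K$, and the other two sides are now present. This proves the claim.

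The exterior of $U$ is a handlebody. Cut it into embedded PL balls along disjoint PL discs, for instance along two parallel copies of a disc system. List the following \emph{cells} in order: the triangles of $U$, these discs, the tetrahedra of $U$, and these balls. The cells cover $M$ and have disjoint interiors, which miss $U^{(1)}$. The boundary of each cell lies in the union of $U^{(1)}$ and the earlier cells. Fix a PL homeomorphism from each cell to a simplex.

Now choose one triangulation $T$ of $M$ such that, for both $K_0$ and $K_1$, every cell is a subcomplex and its homeomorphism is linear on each simplex of $T$. This is possible because only finitely many PL maps are involved \cite{RS}. Applying Lemma~\ref{lem:sweep} to the cells in order gives $U^{(1)}\nearrow T^{(1)}$. Hence $K_0\nearrow T^{(1)}$ and $K_1\nearrow T^{(1)}$.
\end{proof}

\section{Proof of the Giroux Correspondence}\label{sec:GC}

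\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F_0$ and $F_1$ be pages of the two open books. By Gray's Theorem, we may isotope one of them so that both support the same contact structure $\xi$. By Corollary~\ref{cor:spine}, we may take $F_i$ to be the ribbon of a Legendrian spine $K_i$ with $M\setminus K_i$ tight. A small generic contact isotopy of $K_1$ makes it disjoint from $K_0$.

Theorem~\ref{thm:spines} provides a common expansion $G$ of $K_0$ and $K_1$. Make $G$ Legendrian by an ambient isotopy which fixes $K_0\cup K_1$. Triviality of arcs is a topological condition, so $G$ is still an expansion of each $K_i$. Fix $i$, and write
\[
K_i=H_0\subset H_1\subset\dots\subset H_m=G,
\]
where $H_{j+1}$ is obtained from $H_j$ by adding a single trivial edge of $G$.

The exterior of each $H_j$ is a handlebody, by induction on $j$. It lies in $M\setminus K_i$, so it is tight. Thus $\nu(H_j)$ and its exterior form a semi-convex splitting $\cH(H_j)$. An edge of type (i) changes this splitting by a convex isotopy. An edge of type (ii) drills out a smoothly boundary parallel tunnel, so it preserves the class of the splitting by Proposition~\ref{prop:drill}. It follows that
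\[
[\cH(K_0)]=[\cH(G)]=[\cH(K_1)].
\]
Since $F_i$ is already a page, it represents $[\cH(K_i)]$. Therefore $F_0\sim F_1$, which is to say that the two open books admit a common positive stabilisation.
\end{proof}

\section{Overtwisted manifolds}\label{sec:ot}

The argument never asks whether $(M,\xi)$ is tight. In \cite{LV}, one Heegaard surface is moved to another by an isotopy, and in an overtwisted manifold the intermediate handlebodies need not be tight. Here the passage from $K_0$ to $G$ takes place in $M\setminus K_0$, and the passage from $K_1$ to $G$ takes place in $M\setminus K_1$. Both of these are tight for any supporting open books. This is the reason for proving Theorem~\ref{thm:spines} with nested graphs: the usual statement of the Reidemeister--Singer Theorem ends with an isotopy, which could leave both regions.

\end{document}
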